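\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\negl}{\mathrm{negl}}

\title{Instantaneous gap loss of regularity for SQG with fractional diffusion in the whole super-critical Sobolev range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every order of dissipation $\alpha\in(0,2)$ and every $\beta\in(0,2-\alpha)$, we construct small data in $H^\beta(\R^2)$ whose unique global solution of the dissipative surface quasi-geostrophic equation is smooth for $t>0$ and blows up at a power rate as $t\to0$, in a space $H^s$ with $s<\beta$. The range of $\beta$ is optimal.
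\end{abstract}

\section{Introduction}

The surface quasi-geostrophic (SQG) equation describes the boundary temperature of a fast rotating stratified fluid. Since \cite{CMT} it has also served as a two-dimensional model of the 3D Euler equations. We study its dissipative version on $\R^2$,
\begin{equation}\label{SQG}
\p_t w+v(w)\cdot\nabla w+\Lambda^\alpha w=0,\qquad v(w)=\nabla^\perp\Lambda^{-1}w,\qquad \alpha\in(0,2),
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$ and $\nabla^\perp=(-\p_2,\p_1)$.

Every $L^2$ datum has a global weak solution \cite{R}. Smooth data give global smooth solutions when $\alpha>1$ \cite{CW} and when $\alpha=1$ \cite{CV,KNV}. The scaling of the equation preserves the $\dot H^{2-\alpha}$ norm, and \eqref{SQG} is locally well-posed in $H^\beta$ for $\beta\ge2-\alpha$ \cite{Ju,M}. At the other end of the scale, the $L^2$ norm cannot grow. This paper deals with the exponents in between.

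\subsection{Regularity in super-critical Sobolev spaces}

The closest earlier result is due to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}. For $\alpha\in(0,1)$ and $\beta\in(1,2-\alpha)$, they found small $H^\beta$ data whose solution is global, smooth for $t>0$, unique in $L^\infty_tH^1_x$, and unbounded in $H^\beta$ along a sequence of times tending to zero. For $\alpha=1$, Guo and Luo \cite{GL} proved norm inflation from large data in $H^1$, and from small data in $W^{\beta,p}$ with $1<p<2$ and $1\le\beta<2/p$. They left open the case of $H^\beta$ with $\beta<1$.

Without dissipation, ill-posedness in $H^2$ was shown in \cite{CMZ0,JK}, and loss of regularity for $\beta\in(3/2,2)$ in \cite{CMZ0,CMZO2}. A loss of a fixed amount of derivatives, called gap loss, was first obtained for the 2D Euler equations \cite{CMZO}. Chen, Miao and Xie \cite{CMX} recently proved it for inviscid SQG with $\beta\in(1,2)$.

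All of these SQG constructions need at least one derivative on the data. They shear an oscillation of frequency $N$ and amplitude $N^{-\beta}$, and the stability estimate for such a solution loses a factor $\exp(N^{1-\beta})$.

\subsection{Main results}

A \emph{Leray solution} on $[0,T]$ is a weak solution, weakly continuous with values in $L^2$, such that
$$\|w(t)\|_{L^2}^2+2\int_0^t\|\Lambda^{\alpha/2}w\|_{L^2}^2\le\|w(0)\|_{L^2}^2\qquad\text{for all }t\in[0,T].$$
We call it \emph{admissible} if it also belongs to $L^2_{loc}((0,T];H^{1/2})$. We write $H^\infty=\bigcap_mH^m$ and
\begin{equation}\label{gap}
\gamma(\alpha,\beta)=\frac{\beta\,(2-\alpha-\beta)}{3-\beta+(2-\beta)\max\{2/\beta,\,1+\alpha\}} .
\end{equation}

\begin{theorem}\label{main}
Let $\alpha\in(0,2)$, $\beta\in(0,2-\alpha)$ and $\beta-\gamma(\alpha,\beta)<s\le\beta$. There is $a>0$ such that, for any $\epsilon>0$, there exist $w_0$ with $\|w_0\|_{H^\beta}\le\epsilon$ and a global Leray solution
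$w\in C([0,\infty);L^2)\cap C((0,\infty);H^\infty)$
of \eqref{SQG} with datum $w_0$ that satisfies
$$\|w(t)\|_{H^s}\ge t^{-a}\qquad\text{for all sufficiently small }t>0 .$$
Every admissible solution with datum $w_0$, on any interval $[0,T]$, coincides with $w$.
\end{theorem}

\begin{remark}
By the results recalled above, no loss occurs for $\beta=0$ or $\beta\ge2-\alpha$. Theorem \ref{main} therefore identifies all $\beta\ge0$ for which $H^\beta$ regularity can be lost instantly. Theorem \ref{blocks} below, with $\alpha=1$, answers the question of \cite{GL} on $\R^2$ for every $\beta\in(0,1)$. We do not know the largest possible gap, and we do not claim that \eqref{gap} is optimal.
\end{remark}

\begin{remark}
For $\alpha\ge1$ all Leray solutions are admissible. For any $\alpha$, a weak solution in $L^\infty_tH^1_x$ satisfies the energy equality and is admissible, so our uniqueness class contains the one in \cite{CMZ}. See also Remark \ref{sparse}.
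\end{remark}

As in \cite{CMZ}, the data in Theorem \ref{main} consist of pieces that move off to infinity. The loss is nevertheless generic, and the loss of $H^\beta$ generically takes place in every ball.

\begin{theorem}\label{generic}
Let $\alpha,\beta,s$ be as in Theorem \ref{main}. For all $w_0$ in a residual subset of $H^\beta(\R^2)$, every Leray solution with datum $w_0$ satisfies
$$\limsup_{t\to0}\|w(t)\|_{H^s}=\infty,\qquad \limsup_{t\to0}\|\varphi\,w(t)\|_{H^\beta}=\infty\quad\text{for all }\varphi\in C_c^\infty(\R^2)\setminus\{0\}.$$
\end{theorem}

The construction also works without dissipation. In that case the energy inequality in the definition of a Leray solution reads $\|w(t)\|_{L^2}\le\|w(0)\|_{L^2}$.

\begin{theorem}\label{inviscid}
Let $\beta\in(0,2)$, $\beta-\gamma(0,\beta)<s\le\beta$ and $\epsilon>0$. There is $w_0$ with $\|w_0\|_{H^\beta}\le\epsilon$ for which inviscid SQG has exactly one Leray solution on $[0,1]$, and $w(t)\notin H^s$ for all $t\in(0,1]$.
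\end{theorem}

The gap in \cite{CMX} is \eqref{gap} with $\alpha=0$ and with $2/\beta$ replaced by $2/(\beta-1)$, so Theorem \ref{inviscid} enlarges both the range and the gap.

\subsection{Strategy of the proof}

After rescaling, the dissipation has a small coefficient $\nu$. Following \cite{CMZ0,CMZ}, we start from a radial vortex plus an oscillation of angular frequency $N$ and amplitude $N^{-\beta}$. By time $T$ the vortex has raised the frequency to $NT$. Comparing the solution with a pseudo-solution up to that time costs roughly $\exp(T+N^{1-\beta}T^2)$. When $\beta<1$, no polynomially small error survives this. We therefore build a pseudo-solution with accuracy $\exp(-N^{1-2\delta})$, where $\delta$ is arbitrarily small. This is enough for every $\beta>0$, and it allows $T$ to be a power of $N$, which produces the gap.

We choose the vortex so that its angular velocity is almost exactly $\log r$ near $r=1$. The crests of the oscillation are then logarithmic spirals. Such spirals are orbits of a group of rotations and dilations, under which both $v$ and $\Lambda^\alpha$ behave well. In the variables $\log r$ and $N(\theta-t\log r)$, the nonlinearity loses one derivative, with constants independent of $N$ and $t$, and the dissipation preserves analyticity. A Cauchy--Kovalevskaya argument then solves the full nonlinear equation, truncated to a thin ring. The $N$-fold symmetry makes the effect of the truncation exponentially small.

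We tune $\nu$ so that the dissipation destroys the oscillation shortly after it has grown. What remains is close to a radial solution and is global. Finally we glue one such solution for each dyadic $N$.

Several ideas come from earlier work. The gluing, and the use of angular symmetry to control the interaction with the vortex (Lemma \ref{waves}(d)), are from \cite{CMZ}. Coordinates that follow a shear are classical, see \cite{BM}, and were used for SQG in \cite{CMX}. Analytic approximations with exponentially small errors were used to prove ill-posedness of Schr\"odinger equations in \cite{Th}, and analyticity was used for SQG solutions with large gradients in \cite{FR}. The category argument and the uniqueness argument in Theorems \ref{generic} and \ref{inviscid} are of the kind found in \cite{Ga,Y}.

\subsection{Outline of the paper}

Section 2 collects the technical tools. Section 3 constructs the pseudo-solution and uses it to control the true solution for all times. Section 4 contains the gluing and the proofs of the three theorems.

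\section{Technical lemmas}

\subsection{Notation and preliminaries}

We write $\|\cdot\|$ for the $L^2$ norm, $\|f\|_{H^s}=\|(1-\Delta)^{s/2}f\|$, $\|f\|_{\dot H^s}=\|\Lambda^sf\|$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Polar coordinates are $(r,\theta)$, and $\rho=\log r$. If $\psi=\Lambda^{-1}w$, the radial velocity is $v_r(w)=-r^{-1}\p_\theta\psi$, and
\begin{equation}\label{polar}
v(w)\cdot\nabla u=r^{-2}(\p_\rho\psi\,\p_\theta u-\p_\theta\psi\,\p_\rho u).
\end{equation}

We will work with the equation
\begin{equation}\label{SQGnu}
\p_tw+v(w)\cdot\nabla w+\nu\Lambda^\alpha w=0,\qquad\nu\ge0 .
\end{equation}
A solution is called smooth if it is continuous in time with values in $H^\infty$. Set
$$L(w)=\|\nabla w\|_{L^\infty}+\|\nabla v(w)\|_{L^\infty}\le C\|w\|_{H^3}.$$
We use the standard local theory. A datum in $H^\infty$ has a unique smooth solution, which continues as long as $L(w)$ stays bounded. Its $L^2$ norm does not increase, and for integers $m\geq1$
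\begin{equation}\label{energy}
\frac{d}{dt}\|w\|_{\dot H^m}^2+2\nu\|w\|^2_{\dot H^{m+\alpha/2}}\le C_mL(w)\|w\|_{\dot H^m}^2 .
\end{equation}
Suppose $\nu>0$ and $L(w)\le M$ on $[t_0,t]$. Inserting $\|w\|^2_{\dot H^{m+\alpha/2}}\ge K^\alpha(\|w\|_{\dot H^m}^2-K^{2m}\|w\|^2)$, with $\nu K^\alpha=C_mM$, gives
\begin{equation}\label{smoothing}
\|w(t)\|_{\dot H^m}\le\|w(t_0)\|_{\dot H^m}+C_m(M/\nu)^{m/\alpha}\|w(t_0)\| .
\end{equation}
Taking $\nu=M=1$ and $m=3$, we see that smooth solutions of \eqref{SQG} with small $H^3$ data are global.

\begin{lemma}\label{weakstrong}
Let $u$ be a Leray solution of \eqref{SQGnu}, and let $\phi\in C^1([0,T];H^\infty)$ solve \eqref{SQGnu} with a right-hand side $E$. Then
$$\|u(t)-\phi(t)\|\le\Big(\|u(0)-\phi(0)\|+\int_0^t\|E\|\Big)\exp\int_0^t\|\nabla\phi\|_{L^\infty}.$$
\end{lemma}

\begin{proof}
Test the equation for $u$ with $\phi$, and use the energy inequality for $u$ and the energy identity for $\phi$. For $D=u-\phi$ this gives $\|D(t)\|^2\le\|D(0)\|^2-2\int_0^t\!\int D\,(v(D)\cdot\nabla\phi+E)$. Gronwall's inequality finishes the proof.
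\end{proof}

\subsection{Functions with high angular symmetry}

Since $\Lambda^{-1}$ has kernel $(2\pi|x-y|)^{-1}$, for $n\ne0$ we have
\begin{equation}\label{kernel}
\Lambda^{-1}\big(f_n(\rho)e^{in\theta}\big)=e^{in\theta}e^{-\rho/2}\,G_n*\big(e^{3\rho/2}f_n\big),
\end{equation}
where the convolution is in $\rho$ and
$$G_n(z)=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{e^{i|n|\theta}\,d\theta}{\sqrt{2\cosh z-2\cos\theta}}=\frac1\pi\int_{|z|}^\infty\frac{e^{-|n|u}\,du}{\sqrt{2\cosh u-2\cosh z}} .$$
The second formula follows by moving the contour onto the cut $\theta\in i[|z|,\infty)$. The kernel $G_n$ is even and positive. From $2\cosh u-2\cosh z\ge u^2-z^2$ and Fubini's theorem,
\begin{equation}\label{moments}
\int_\R|z|^de^{|n||z|/2}G_n(z)\,dz\le\int_0^\infty u^de^{-|n|u/2}du=\Big(\frac2{|n|}\Big)^{d+1},\qquad d=0,1 .
\end{equation}

A function is \emph{$N$-fold symmetric} if all its angular frequencies are multiples of $N$. We call it an \emph{$N$-wave} if, in addition, its radial part (its average in $\theta$) vanishes.

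\begin{lemma}\label{waves}
Let $\alpha\in[0,2)$, $N\ge3$, and let $f\in H^2$ be a real $N$-wave. Let $\mu(\rho)$ be bounded above and below by positive constants, with $|\p_\rho\log\mu|\le N/3$. Then, with an absolute constant $C$:
\begin{itemize}
\item[(a)] $N^\alpha\|r^{-\alpha/2}f\|^2\le\|\Lambda^{\alpha/2}f\|^2$.
\item[(b)] $\int\mu^2f\,\Lambda^\alpha f\ge0$.
\item[(c)] $\|\mu\,v_r(f)\|\le C\|\mu f\|$.
\item[(d)] If $b$ is radial and $\langle x\rangle^2|\nabla b|+\langle x\rangle^3|\nabla^2b|\le B$, then
$$\Big|\int f\,v(f)\cdot\nabla b\Big|\le CBN^{-1-\alpha}\|\Lambda^{\alpha/2}f\|^2 .$$
This last bound holds for every real $N$-fold symmetric $f\in H^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $N$-waves, $N\|f/r\|\le\|r^{-1}\p_\theta f\|\le\|\Lambda f\|$. Complex interpolation on the space of $N$-waves gives (a).

(b) Integrating by parts and applying the last inequality to $\mu f$,
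$$\int\mu^2f\Delta f=-\|\nabla(\mu f)\|^2+\|f\nabla\mu\|^2\le0 .$$
So $e^{t\Delta}$ is a contraction on $N$-waves for the norm $\|\mu\,\cdot\|$. For $\alpha>0$, the operator $e^{-t\Lambda^\alpha}$ is an average of heat operators with respect to a probability measure, so it is a contraction too. Now differentiate at $t=0$. The case $\alpha=0$ is trivial.

(c) By \eqref{kernel}, the $n$-th mode of $rv_r(f)$ is $-in\,(e^{-z/2}G_n)*(rf_n)$. Since $N/3+1/2\le|n|/2$, the claim follows from \eqref{moments} and Young's inequality in $L^2(d\rho)$.

(d) The radial part of $f$ does not contribute, so we may assume that $f$ is an $N$-wave. Put $q=r^{-1}\p_rb$ and $g_n=e^{3\rho/2}f_n$. The integral is real. Using \eqref{kernel} and taking real parts, it equals
$$-\pi\sum_nin\iint G_n(\rho-\rho')\,\big(q(\rho)-q(\rho')\big)\,g_n(\rho')\,\overline{g_n(\rho)}\,d\rho\,d\rho' .$$
We have $|\p_\rho q|\le CBr^{-1-\alpha}$. With $z=\rho-\rho'$, this gives
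$$|q(\rho)-q(\rho')|\le CB|z|e^{3|z|/2}e^{-(1+\alpha)(\rho+\rho')/2}.$$
By \eqref{moments} the sum is at most $CBN^{-1}\|r^{-\alpha/2}f\|^2$, and we conclude with (a).
\end{proof}

\subsection{A Cauchy--Kovalevskaya lemma and the choice of the vortex}

The next lemma is a quadratic case of the abstract Cauchy--Kovalevskaya theorem \cite{Ni}. We include the proof because we need a propagator in the statement.

\begin{lemma}\label{CK}
Let $(X_\sigma,\|\cdot\|_\sigma)$, $0<\sigma\le\sigma_0$, be Banach spaces with $X_\sigma\subset X_{\sigma'}$ and $\|\cdot\|_{\sigma'}\le\|\cdot\|_\sigma$ for $\sigma'<\sigma$. Let $S(t,t')$ and $\mathcal L_t$ be linear and $\mathcal B_t$ bilinear, all strongly measurable in $0\le t'\le t\le T$. Suppose that, for some $A\ge1$, $\epsilon>0$ and all $\sigma'<\sigma$,
$$\|S(t,t')F\|_\sigma\le A\|F\|_\sigma,\qquad\|\mathcal L_tF\|_{\sigma'}\le\frac{A\epsilon\|F\|_\sigma}{\sigma-\sigma'},\qquad\|\mathcal B_t(F,F')\|_{\sigma'}\le\frac{A\|F\|_\sigma\|F'\|_\sigma}{\sigma-\sigma'} .$$
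If $\|F^{in}\|_{\sigma_0}\le\epsilon$ and $200A^3\epsilon T\le\sigma_0$, then
$$F(t)=S(t,0)F^{in}+\int_0^tS(t,t')\big[\mathcal L_{t'}F+\mathcal B_{t'}(F,F)\big]dt'$$
has a solution on $[0,T]$ with $\|F(t)\|_{\sigma_0/2}\le2A\|F^{in}\|_{\sigma_0}$.
\end{lemma}

\begin{proof}
Let $F^1=S(t,0)F^{in}$ and, for $n\ge2$,
$$F^n=\int_0^tS(t,t')\Big[\mathcal L_{t'}F^{n-1}+\sum_{i=1}^{n-1}\mathcal B_{t'}(F^i,F^{n-i})\Big]dt'.$$
Let $c_1=1$ and $c_n=\sum_{i=1}^{n-1}c_ic_{n-i}\le4^{n-1}$ be the Catalan numbers. We claim that, for $\sigma<\sigma_0$,
$$\|F^n(t)\|_\sigma\le A\|F^{in}\|_{\sigma_0}\,c_n\Big(\frac{4eA^3\epsilon\,t}{\sigma_0-\sigma}\Big)^{n-1}.$$
For the inductive step, estimate the earlier terms at the index $\sigma+(\sigma_0-\sigma)/n$. This costs a factor $\frac n{\sigma_0-\sigma}(1-\frac1n)^{2-n}\le\frac{en}{\sigma_0-\sigma}$. The time integral gains $\frac t{n-1}$, and $\frac n{n-1}\le2$. The claim follows because $c_{n-1}\le c_n$. At $\sigma=\sigma_0/2$ the series $F=\sum F^n$ is dominated by a geometric series of ratio $1/2$, and its sum solves the equation in $X_\sigma$ for $\sigma<\sigma_0/2$.
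\end{proof}

Our vortex has to be flat near $r=1$, with angular velocity $\log r$ there, and the dissipation must not spoil this too quickly.

\begin{lemma}\label{vortex}
Let $\alpha\in(0,2)$ and $J\in\mathbb N$. There is a real radial function $g$, with $\hat g\in C_c^\infty(\{1<|\xi|<2\})$, with the following property. For $0\le u\le1$, let $g_u=e^{-u\Lambda^\alpha}g$ and $\Omega_u=r^{-1}\p_r\Lambda^{-1}g_u$. Then $\Omega_u$ and $\p_rg_u$ are entire functions of $\rho$, bounded by $C\exp(2|e^\rho|)$, and for complex $|\rho|\le1$
$$|\Omega_u-\rho|\le C(|\rho|^J+u^{2/\alpha}),\qquad|\p_rg_u|\le C(|\rho|^J+u^{1/\alpha}).$$
\end{lemma}

\begin{proof}
Take $g(r)=\int\phi(\xi)J_0(r\xi)\,d\xi$, where $\phi\in C_c^\infty(1,2)$ is real and $J_0(\xi)=\sum_{q\ge0}c_q\xi^{2q}$ is the Bessel function. All the $c_q$ are nonzero. Applying $\Lambda^p$ multiplies $\phi$ by $\xi^p$, and the growth bound follows from $|J_0'(z)|+|J_0'(z)/z|\le Ce^{|z|}$.

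Consider the finite set
$$\mathcal P=\{j\alpha-1:\ 0\le j<2/\alpha\}\cup\{j\alpha:\ 0\le j<1/\alpha\}\subset[-1,1),$$
where $j$ is an integer. For $p\in\mathcal P$ and $1\le d\le J$, the value of $\p_\rho^d\Lambda^pg$ at $\rho=0$ is the integral of $\phi$ against
$$\xi^p(\xi\p_\xi)^dJ_0(\xi)=\sum_{q\ge1}c_q(2q)^d\xi^{p+2q}.$$
These functions are linearly independent on $(1,2)$. Indeed, a linear relation with coefficients $a_{p,d}$ extends to $(0,\infty)$ by analyticity. The exponents $p+2q$ are distinct, so each polynomial $\sum_da_{p,d}x^d$ vanishes at all positive even integers, and is therefore zero.

We can thus prescribe all these values. We choose them so that
$$\p_\rho\Lambda^{-1}g=\rho e^{2\rho}+O(\rho^J),\qquad\p_\rho\Lambda^pg=O(\rho^J)\quad\text{for }p\in\mathcal P\setminus\{-1\}.$$
Expanding $e^{-u\xi^\alpha}$ in powers of $u$, with remainder of order $\lceil2/\alpha\rceil$ or $\lceil1/\alpha\rceil$, gives the two estimates.
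\end{proof}

\section{The pseudo-solution}

In this section either $\alpha\in(0,2)$ (the dissipative case) or $\alpha=0$ (the inviscid case). Fix
$$0<\beta<2-\alpha,\qquad0<\tau<\min\Big\{\frac\beta2,\frac1{1+\alpha}\Big\},\qquad\kappa=\frac12\min\{\beta-2\tau,\,1-\tau\}.$$
Let $\delta\in(0,\kappa/2)$ be small depending on $\alpha,\beta,\tau$, and let the integer $N$ be large depending also on $\delta$. Put
\begin{equation}\label{param}
T=N^\tau,\qquad\ell=N^{-\delta},\qquad M=N^{1-\tau-\kappa},\qquad\nu=\frac1{\ell T(NT)^\alpha},
\end{equation}
except that $\nu=0$ in the inviscid case. Then
\begin{equation}\label{rel}
MT=N^{1-\kappa},\quad1+N^{1-\beta}T\le2N^{-\kappa}M,\quad(N^{-\beta}+N^{-1})T\le2N^{-2\kappa},\quad T^{1+\alpha}\le N .
\end{equation}
In the dissipative case we take $\delta\le\alpha\tau$, so that
\begin{equation}\label{relnu}
\nu T\le N^{-\alpha},\qquad\nu\ge\ell^{-1}N^{-1-\alpha}.
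\end{equation}

Constants $C,c>0$ may depend on $\delta$, but not on $N$ or $t$. We use two further conventions.
\begin{itemize}
\item $X\lessapprox Y$ means $X\le C\ell^{-C_0}Y$, where the exponent $C_0$ does \emph{not} depend on $\delta$. Such a loss is absorbed by any given positive power of $N$ once $\delta$ is small. We use this only finitely many times.
\item A quantity is \emph{negligible}, written $\negl$, if it is $O(e^{-cN\ell^2})$. Since $2\delta<\kappa$, it stays negligible after multiplication by $N^C$ or by $e^{CMT}$.
\end{itemize}

Let $g$ be given by Lemma \ref{vortex} with $J\ge2/\delta$. In the inviscid case, use the lemma with $\alpha=1$ and $u=0$. Then $\bar g(t)=e^{-\nu t\Lambda^\alpha}g$ is a radial solution of \eqref{SQGnu}, and we denote its angular velocity by $\bar\Omega$. Define an envelope and an analytic cut-off by
$$\Phi(\rho)=\exp\big(-\cosh(\rho/\ell^2)\big),\qquad\chi=\|\Phi\|_{L^1(\R)}^{-1}\ \Phi*1_{[-2\ell,2\ell]} .$$
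We study the smooth solution $w$ of \eqref{SQGnu} with the Schwartz datum
\begin{equation}\label{datum}
w(0)=g+N^{-\beta}r^{-1}\Phi(\rho)\cos N\theta .
\end{equation}
The second term has $L^2$ norm $c\,\ell N^{-\beta}$ and $H^m$ norm at most $C_mN^{m-\beta}$. Hence $\|w(0)\|_{H^\beta}\le C$.

The pseudo-solution comes from the truncated equation
\begin{equation}\label{trunc}
\p_tW+\rho\,\p_\theta W+\nu\Lambda^\alpha W=-\chi\big[(\bar\Omega-\rho)\p_\theta W+v(W)\cdot\nabla\bar g+v(W)\cdot\nabla W\big],
\end{equation}
with $W(0)=w(0)-g$. If $\chi$ were equal to $1$, this would be the exact equation for $w-\bar g$.

\subsection{Solving the truncated equation}

The \emph{profile} at time $t$ of an $N$-fold symmetric function $W$ is the function $F$ defined by
$$W=r^{-1}F(\rho,y),\qquad y=N(\theta-t\rho),\qquad F=\sum_{j\in\mathbb Z}F_j(\rho)e^{ijy}.$$
We have $\|W\|^2=2\pi\sum_j\|F_j\|_{L^2(\R)}^2$, and the profile of $(\p_t+\rho\p_\theta)W$ is $\p_tF$. Let $\eta$ be the Fourier variable dual to $\rho$. For $0<\sigma\le\sigma_0:=\ell^2/2$, set
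$$|F|_{\sigma,d}=\sum_j\big\|(1+|j|+|\eta|)^de^{\sigma(|j|+|\eta|)}\hat F_j\big\|_{L^2_\eta},\qquad\|F\|_\sigma=|F|_{\sigma,2}+N|F_0|_{\sigma,1}.$$
The factor $N$ is needed because a radial perturbation of size $1/N$ already shifts the phase $y$ at unit speed. Young's inequality gives
\begin{equation}\label{algebra}
|FF'|_{\sigma,d}\le C|F|_{\sigma,\max\{d,1\}}|F'|_{\sigma,d},\qquad d=0,1,2,
\end{equation}
and comparing the weights gives
\begin{equation}\label{cauchy}
\|F\|_{\sigma'}\le\frac{|F|_{\sigma,1}+N|F_0|_{\sigma,0}}{\sigma-\sigma'},\qquad\sigma'<\sigma .
\end{equation}
The constants in the next two lemmas are absolute.

\begin{lemma}\label{linear}
Written for profiles, the equation $\p_tW+\rho\p_\theta W+\nu\Lambda^\alpha W=0$ has a propagator $S(t,t')$, and $\|S(t,t')F\|_\sigma\le C\|F\|_\sigma$.
\end{lemma}

\begin{proof}
If $\nu=0$, then $S$ is the identity. Let $\nu>0$, fix $j$, and put $n=jN$. The map $V_tF=(2\pi)^{-1/2}r^{-1}F(\rho)e^{in(\theta-t\rho)}$ is unitary from $L^2(\R)$ onto the functions of angular frequency $n$. The equation becomes
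$$\p_tF+\nu\mathcal A(t)F=0,\qquad\mathcal A(t)=V_t^{-1}\Lambda^\alpha V_t\ge0 .$$
On this angular mode $|n|\|f/r\|\le\|\nabla f\|$. So multiplication by $e^{\pm int\rho}$ is bounded on $H^1$, locally uniformly in $t$, and by interpolation also on $H^{\alpha/2}$. The form domain of $\mathcal A(t)$ is therefore independent of $t$.

Lions' theorem on time-dependent coercive forms \cite[Chapter 3]{LM} now applies for every complex $\nu'$ with positive real part. It states that $\p_tF+\nu'\mathcal A(t)F=R$, with $R\in L^2_tL^2$ and datum in $L^2$, has a unique solution that is continuous in $L^2$ and square integrable in the form domain. This solution satisfies
\begin{equation}\label{linenergy}
\tfrac12\tfrac d{dt}\|F\|^2\le\operatorname{Re}\langle R,F\rangle .
\end{equation}
So the propagator $S_{\nu'}$ is a contraction on $L^2(\R)$. It is holomorphic in $\nu'$, because the problem is uniquely solvable and depends affinely on $\nu'$.

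Let $U_zF=F(\cdot+z)$. Up to a constant factor, $V_t$ conjugates $U_z$ to the dilation by $e^z$. The homogeneity of $\Lambda^\alpha$ gives
$$U_zS_\nu F=S_{\nu e^{-\alpha z}}U_zF,\qquad z\in\R .$$
The contractions $S_{\nu e^{-\alpha z}}$ are holomorphic in $|\operatorname{Im}z|<\pi/4$. Their first two derivatives in $z$ are therefore bounded on $|\operatorname{Im}z|\le1/2$. If $\hat F$ has compact support, the identity extends to complex $z$, with $U_z$ the multiplier $e^{iz\eta}$. Differentiating at $z=\mp i\sigma$, we obtain
$$\big\|\eta^de^{\pm\sigma\eta}\widehat{S_\nu F}\big\|\le C\big\|(1+|\eta|)^de^{\sigma|\eta|}\hat F\big\|,\qquad d=0,1,2 .$$
The lemma follows by density and summation in $j$.
\end{proof}

Let $W,W'$ have profiles $F,F'$, and write $\Lambda^{-1}W=\Psi(\rho,y)$. The terms containing $t$ cancel in \eqref{polar}, and the profile of $v(W)\cdot\nabla W'$ is $r^{-2}Q(F,F')$, where
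$$Q(F,F')=N\big[\p_\rho\Psi\,\p_yF'-\p_y\Psi\,(\p_\rho F'-F')\big].$$
Let $Q^{sym}(F,F')=\frac12(Q(F,F')+Q(F',F))$.

\begin{lemma}\label{bilinear}
For all $t$ we have $|N\p_y\Psi|_{\sigma,1}\le2|F|_{\sigma,1}$ and
$$|Q^{sym}(F,F')|_{\sigma,1}+N|Q^{sym}(F,F')_0|_{\sigma,0}\le C\|F\|_\sigma\|F'\|_\sigma .$$
\end{lemma}

\begin{proof}
For $j\ne0$ and $n=jN$, formulas \eqref{kernel} and \eqref{moments} give
$$\hat\Psi_j=K_j\hat F_j,\qquad K_j(\eta)=\int G_n(z)e^{-z/2}e^{i(nt-\eta)z}dz,\qquad|K_j|\le\frac2{|n|}.$$
For $j=0$ only $\p_\rho\Psi_0$ appears. Since $v$ is an isometry of $L^2$ that commutes with dilations, $F_0\mapsto\p_\rho\Psi_0$ is an isometry of $L^2(\R)$ that commutes with translations. It is thus a Fourier multiplier of modulus one. These facts give the bound on $\p_y\Psi$, and also $|N\p_\rho\Psi|_{\sigma,1}\le2\|F\|_\sigma$. The bound on $|Q^{sym}|_{\sigma,1}$ then follows from \eqref{algebra}.

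For the zero mode, integration by parts in $y$ gives
$$2Q^{sym}(F,F')_0=(1-\p_\rho)\sum_{j\ne0}ijN\,\big(\Psi_jF'_{-j}-F_j\Psi'_{-j}\big).$$
The symbol of the last bracket is $K_j(\eta)-K_{-j}(\eta')$. Since $G_n=G_{-n}$ is even, \eqref{moments} gives
$$|K_j(\eta)-K_{-j}(\eta')|\le\int G_n(z)\big|e^{-z/2}-e^{z/2}e^{i(\eta+\eta')z}\big|dz\le\frac{4(1+|\eta+\eta'|)}{n^2}.$$
Hence
$$N|Q^{sym}(F,F')_0|_{\sigma,0}\le C\sum_j\big\|(1+|\eta|)^2e^{\sigma|\eta|}\,(|\hat F_j|*|\hat F'_{-j}|)\big\|\le C|F|_{\sigma,2}|F'|_{\sigma,2}.\qedhere$$
\end{proof}

Next we bound the coefficients of \eqref{trunc}. On the real line, $0\le\chi\le1$ and $|\p_\rho\chi|\le C\ell^{-2}$, and $1-\chi$ is negligible for $|\rho|\le\ell$. On the strip $|\operatorname{Im}\rho|\le\ell^2$ we have $|\Phi|\le\exp(-\frac12\cosh(\operatorname{Re}\rho/\ell^2))$. So on this strip $|\chi|\le C$, and
\begin{equation}\label{chi}
|\chi(\rho)|\le C\exp\Big(-\frac14\cosh\frac{\operatorname{Re}\rho}{2\ell^2}\Big)\qquad\text{if }|\operatorname{Re}\rho|\ge4\ell .
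\end{equation}
For complex $|\rho|\le5\ell$ and $t\le T$, Lemma \ref{vortex} and \eqref{relnu} give $N|\bar\Omega-\rho|+|\p_r\bar g|\le C/N$. In the rest of the strip, \eqref{chi} beats both the growth of these functions and any power of $N$. Shifting the contour in the Fourier transform, we conclude that
\begin{equation}\label{coef}
|\Phi|_{\sigma_0,2}+|r^{-2}\chi|_{\sigma_0,1}\lessapprox1,\qquad N|\chi(\bar\Omega-\rho)|_{\sigma_0,1}+|\chi\p_r\bar g|_{\sigma_0,1}\lessapprox N^{-1}.
\end{equation}

The profile of the right-hand side of \eqref{trunc} is $\mathcal L_tF+\mathcal B_t(F,F)$, with
$$\mathcal L_tF=-\chi(\bar\Omega-\rho)N\p_yF+\chi\,\p_r\bar g\,N\p_y\Psi,\qquad\mathcal B_t=-r^{-2}\chi\,Q^{sym}.$$
Note that $\mathcal L_tF$ has no zero mode. By \eqref{algebra}, \eqref{cauchy}, \eqref{coef} and Lemmas \ref{linear} and \ref{bilinear}, the bounds required in Lemma \ref{CK} hold with $A\lessapprox1$ and $\epsilon\lessapprox N^{-\beta}+N^{-1}$. The condition $200A^3\epsilon T\le\sigma_0$ follows from \eqref{rel}. We obtain a real solution $W^*$ of \eqref{trunc} on $[0,T]$, whose profile satisfies
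\begin{equation}\label{profile}
\|F^*(t)\|_{\ell^2/4}\lessapprox N^{-\beta}.
\end{equation}

Write $W^*=h^*+f^*$, with $h^*$ radial and $f^*$ an $N$-wave. Fix a radial $\zeta\in C_c^\infty(\{1/2<r<2\})$, independent of $N$, with $0\le\zeta\le1$ and $\zeta=1$ near $r=1$. The pseudo-solution is
$$\bar w=b+\bar f,\qquad b=\bar g+h^*,\qquad\bar f=\zeta f^* .$$
For $t\ge T$ we continue $b$ as the radial solution $e^{-\nu(t-T)\Lambda^\alpha}b(T)$ of \eqref{SQGnu}.

\begin{lemma}\label{pseudo}
For $t\le T$ and each fixed $d\ge0$,
\begin{equation}\label{pointwise}
|\nabla^dW^*|+|\nabla^df^*|\lessapprox r^{-1-d}N^{-\beta}(NT)^d,
\end{equation}
and $L(\bar w)\le M/4$. For all $t\ge0$ we have $\|b\|_{H^m}\le N^{C_m}$ and
\begin{equation}\label{bbound}
\|b\|+L(b)+\|\langle x\rangle^2\nabla b\|_{L^\infty}+\|\langle x\rangle^3\nabla^2b\|_{L^\infty}\le C .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{profile}, each fixed derivative of $F^*$ in $(\rho,y)$ is $\lessapprox N^{-\beta}$ in $L^\infty$. The chain rule gives \eqref{pointwise}.

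The radial part of \eqref{trunc} reads
$$b(t)=e^{-\nu t\Lambda^\alpha}g+\int_0^{\min\{t,T\}}e^{-\nu(t-t')\Lambda^\alpha}H(t')\,dt',\qquad H=-r^{-3}\chi\,Q(F^*,F^*)_0 .$$
By Lemma \ref{bilinear}, \eqref{profile} and \eqref{chi}, $H$ is a Schwartz function on $\R^2$, and each fixed Schwartz seminorm of it is $\lessapprox N^{-1}$. This gives the $H^m$ bounds.

The derivatives of order $d$ of $e^{-u|\xi|^\alpha}$ are $O(|\xi|^{-d})$, uniformly in $u\ge0$, and $|\xi|^{-1}$ is locally integrable. So the Fourier transform of $\nabla^de^{-u\Lambda^\alpha}H$ has $d+1$ derivatives in $L^1$. It follows that the norms in \eqref{bbound} of $e^{-u\Lambda^\alpha}H$ are bounded by one fixed Schwartz seminorm of $H$, uniformly in $u$. The same holds for $g$. Since $T/N\le N^{-2\kappa}$, we get \eqref{bbound}.

Finally, $L(\bar f)\le C\|\bar f\|_{C^{1,\delta}}\lessapprox N^{1-\beta}T$, by \eqref{pointwise} and $(NT)^\delta\le\ell^{-2}$. Together with \eqref{rel}, this gives $L(\bar w)\le M/4$.
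\end{proof}

\subsection{Controlling the solution with the pseudo-solution}

By uniqueness, $w$ is $N$-fold symmetric. We write $w=w_{rad}+f$, with $w_{rad}$ radial and $f$ an $N$-wave.

\begin{lemma}\label{short}
The solution $w$ exists on $[0,T]$, and there $L(w)\le M/2$. On this interval $\|f-f^*\|$ is negligible, and $w_{rad}-b$ and $f-\bar f$ are negligible in every $H^m$.
\end{lemma}

\begin{proof}
At $t=0$ the statement follows from \eqref{datum} and Lemma \ref{pseudo}. By continuity, it suffices to prove it on any interval $[0,T']\subset[0,T]$ where $w$ exists and $L(w)\le M$. On such an interval, \eqref{energy} gives
\begin{equation}\label{crude}
\|w\|_{H^m}\le e^{C_mMT}.
\end{equation}

\emph{Step 1: $f$ is concentrated on the ring.} On each circle, $v_r(w)$ has zero mean and period $2\pi/N$. Also $v(w)$ vanishes at the origin by symmetry, so $|\p_\theta v_r(w)|\le2rM$. Therefore
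\begin{equation}\label{vr}
|v_r(w)|\le CrM/N .
\end{equation}
By \eqref{SQGnu}, the function
\begin{equation}\label{feq}
\p_tf+v(w)\cdot\nabla f+v_r(f)\,\p_rw_{rad}+\nu\Lambda^\alpha f
\end{equation}
is radial. It is thus orthogonal to $\mu^2f$, where
$$\mu=\exp\Big(\frac N3\min\big\{(|\rho|-\ell/4)_+,\,R\big\}\Big),\qquad R>0 .$$
Lemma \ref{waves}(b),(c) and \eqref{vr} give $\frac d{dt}\|\mu f\|^2\le CM\|\mu f\|^2$. We have $\|\mu f(0)\|\le C$ uniformly in $R$, and so
$$\|\mu f\|+\|\mu\,v_r(f)\|\le Ce^{CMT}.$$
Let $R\to\infty$. The limit weight is at least $e^{N|\rho|/6}$ for $|\rho|\ge\ell/2$. Hence $\langle x\rangle^4f$ and $v_r(f)$ are negligible in $L^2(\{|\rho|\ge\ell/2\})$.

Take a smooth $\varphi\ge0$ that vanishes for $|\rho|\le\ell/2$, equals $\langle x\rangle^4$ for $|\rho|\ge\ell$, and satisfies $\varphi+\ell|\nabla\varphi|\le C\langle x\rangle^4$. From
$$\int\varphi|\nabla f|^2=-\int f\,(\varphi\Delta f+\nabla\varphi\cdot\nabla f)$$
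and \eqref{crude}, we see that $\langle x\rangle^2\nabla f$ is negligible in $L^2(\{|\rho|\ge\ell\})$.

\emph{Step 2: the truncation error.} The function $w-\bar g$ solves \eqref{trunc} with the additional source
$$E=(1-\chi)\big[\rho\,\p_\theta f-v(w)\cdot\nabla f-v_r(f)\,\p_rw_{rad}\big].$$
For $|\rho|\le\ell$ the factor $1-\chi$ is negligible, and the bracket is controlled by \eqref{crude}. For $|\rho|\ge\ell$ we use Step 1, \eqref{crude} and $|\rho\,\p_\theta f|\le C\langle x\rangle^2|\nabla f|$. Hence $\|E\|$ is negligible.

\emph{Step 3: comparison.} The difference $D=w-\bar g-W^*$ vanishes at $t=0$ and solves
$$\p_tD+\rho\,\p_\theta D+\nu\Lambda^\alpha D=E-\chi\big[v(w)\cdot\nabla D-\rho\,\p_\theta D+v(D)\cdot\nabla(\bar g+W^*)\big].$$
We apply \eqref{linenergy} to each mode, sum, and integrate by parts. This is allowed by \eqref{pointwise}, because $\chi$ vanishes to infinite order at the origin and at infinity. We get
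$$\tfrac12\tfrac d{dt}\|D\|^2\le\big(\|v(w)\cdot\nabla\chi\|_{L^\infty}+\|\chi\nabla(\bar g+W^*)\|_{L^\infty}\big)\|D\|^2+\|E\|\|D\| .$$
By \eqref{vr}, \eqref{pointwise} and \eqref{rel}, the coefficient of $\|D\|^2$ is at most $CM$. So $\|D\|$ is negligible.

The radial and non-radial parts of $D$ are $w_{rad}-b$ and $f-f^*$. By Step 1, $f-\bar f=(1-\zeta)f+\zeta(f-f^*)$ is negligible in $L^2$ as well. Interpolating with the $H^{2m}$ bounds from \eqref{crude} and Lemma \ref{pseudo} shows that $w_{rad}-b$ and $f-\bar f$ are negligible in $H^m$. In particular $L(w)\le L(\bar w)+1\le M/2$.
\end{proof}

We can now show that the Sobolev norms grow.

\begin{lemma}\label{growth}
There is $C_1>0$, independent of $\delta$, such that with $t_*=\ell^{C_1}T$
$$\|w(t)\|_{\dot H^s}\ge c\,\ell N^{-\beta}(Nt)^s\qquad\text{for }12\le t\le t_*,\quad0\le s\le2 .$$
\end{lemma}

\begin{proof}
The vector field $Z=x\cdot\nabla+t\p_\theta$ annihilates $y$, and acts on profiles as $\p_\rho-1$. Splitting at $|\eta|=N$ and using \eqref{profile}, we find $\|Zf^*\|\le(N+1)\|f^*\|+\negl$. With Lemma \ref{short}, this gives $\|Z\bar f\|\le2N\|\bar f\|+\negl$.

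Let $P$ be the Fourier projection onto $|\xi|\le Nt/8$, which commutes with $\p_\theta$. Since $\bar f$ is an $N$-wave supported in $|x|\le2$,
$$Nt\|P\bar f\|\le\|P(t\p_\theta\bar f)\|=\big\|P\big(Z\bar f-\operatorname{div}(x\bar f)+2\bar f\big)\big\|\le\Big(2N+\frac{Nt}4+2\Big)\|\bar f\|+\negl .$$
For $t\ge12$ we deduce $\|Pf\|\le\frac12\|f\|+\negl$, and therefore
\begin{equation}\label{freq}
\|f\|_{\dot H^s}\ge\tfrac12(Nt/8)^s\|f\|-\negl,\qquad12\le t\le T .
\end{equation}

Next, test \eqref{feq} with $f$. By Lemma \ref{short}, \eqref{bbound} and Lemma \ref{waves}(d),
\begin{equation}\label{balance}
\Big|\tfrac12\tfrac d{dt}\|f\|^2+\nu\|\Lambda^{\alpha/2}f\|^2\Big|\le CN^{-1-\alpha}\|\Lambda^{\alpha/2}f\|^2+\negl .
\end{equation}
From \eqref{pointwise} we have $\|\Lambda^{\alpha/2}f\|^2\lessapprox N^{-2\beta}(NT)^\alpha$. Then \eqref{param} and $T^{1+\alpha}\le N$ give
$$\Big|\frac d{dt}\|f\|^2\Big|\lessapprox\frac{N^{-2\beta}}T .$$
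Since $\|f(0)\|=c\,\ell N^{-\beta}$, we get $\|f(t)\|\ge\frac12\|f(0)\|$ for $t\le\ell^{C_1}T$, if $C_1$ is large. The lemma follows from \eqref{freq} and $\|w\|_{\dot H^s}\ge\|f\|_{\dot H^s}$.
\end{proof}

Between $t_*$ and $T$ the dissipation removes the oscillation, and this makes the solution global.

\begin{lemma}\label{long}
In the dissipative case, $w$ is global and $\|w(t)\|_{H^m}\le N^{C_m}$ for all $t\ge0$. For $t\ge2T$,
$$\|w(t)\|_{\dot H^m}\le C_m(\nu t)^{-m/\alpha}+C_me^{-c/\ell}.$$
\end{lemma}

\begin{proof}
By \eqref{relnu}, the first term on the right of \eqref{balance} is at most half the dissipation. Using \eqref{freq} with $s=\alpha/2$, we find on $[T/2,T]$
$$\frac d{dt}\|f\|^2\le-c\,\nu(NT)^\alpha\|f\|^2+\negl=-\frac c{\ell T}\|f\|^2+\negl .$$
Hence $U=w-b$ satisfies $\|U(T)\|\le Ce^{-c/\ell}$.

For $t\ge T$, the function $b$ is an exact solution. As long as $w$ exists, Lemma \ref{waves}(d), \eqref{bbound} and \eqref{relnu} give
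$$\tfrac12\tfrac d{dt}\|U\|^2=-\nu\|\Lambda^{\alpha/2}U\|^2-\int U\,v(U)\cdot\nabla b\le0 .$$
As long as $L(w)\le M$, Lemmas \ref{pseudo} and \ref{short} and \eqref{smoothing} give $\|w\|_{H^m}+\|b\|_{H^m}\le N^{C_m}$. Now $e^{-c/\ell}$ decays faster than any power of $N$. Interpolation therefore gives $\|U\|_{H^m}\le C_me^{-c/\ell}$, with a smaller $c$. So $L(w)\le C\le M/2$, and by continuity all these bounds hold for all times. Finally, $\|b(t)\|_{\dot H^m}\le C_m(\nu(t-T))^{-m/\alpha}\|b(T)\|$.
\end{proof}

\section{Loss of regularity}

We first undo the scaling and record what we need from Section 3.

\begin{theorem}\label{blocks}
Let $\alpha,\beta,s$ be as in Theorem \ref{main}. There are $p,q>0$ and, for every large integer $N$, a global smooth solution $w_N$ of \eqref{SQG} with Schwartz datum such that
$$\|w_N(0)\|_{H^\beta}\le N^{-q},\qquad\|w_N(t)\|_{H^s}\ge N^q\quad\text{for }(2N)^{-p}\le t\le N^{-p},$$
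and $\sup_{t\ge t_0}\|w_N(t)\|_{H^m}\le C_{m,t_0}N^{-q}$ for all $m$ and all $t_0>0$.

If $\beta,s$ are as in Theorem \ref{inviscid}, there are smooth inviscid solutions $w_N$ on $[0,1]$, with Schwartz data, such that $\|w_N(0)\|_{H^\beta}\to0$ and $\|w_N(t)\|_{H^s}\to\infty$ uniformly on each interval $[t_0,1]$ with $t_0>0$.
\end{theorem}

\begin{proof}
Apply Section 3 with an exponent $\beta'$ slightly larger than $\beta$, and set
$$w_N(x,t)=\lambda^{1-\beta'}w(\lambda x,\lambda^{2-\beta'}t),\qquad\lambda^{2-\alpha-\beta'}=\nu^{-1}.$$
Then $\lambda$ is a positive power of $N$, the function $w_N$ solves \eqref{SQG}, and each $\dot H^m$ norm is multiplied by $\lambda^{m-\beta'}$. In particular $\|w_N(0)\|_{H^\beta}\le C\lambda^{\beta-\beta'}$.

Define $p$ by $N^{-p}=\lambda^{\beta'-2}t_*$. It is positive, since $\lambda^{\beta'-2}T=\lambda^{-\alpha}\nu T\le\lambda^{-\alpha}$. For small $\delta$ we have $t_*\to\infty$, so on the stated interval Lemma \ref{growth} gives
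$$\|w_N(t)\|_{H^s}\ge c\,\ell\,\lambda^{s-\beta'}N^{-\beta'}(Nt_*)^s .$$
The right-hand side is a constant times a power of $N$. As $\delta\to0$ and then $\beta'\to\beta$, its exponent tends to
\begin{equation}\label{exponent}
\beta\tau-(\beta-s)\Big(1+\tau+\frac{\alpha+(1+\alpha)\tau}{2-\alpha-\beta}\Big)=\beta\tau-(\beta-s)\,\frac{2-\beta+(3-\beta)\tau}{2-\alpha-\beta}.
\end{equation}
Since $\beta-s<\gamma(\alpha,\beta)$, this is positive when $\tau$ is close to $\min\{\beta/2,1/(1+\alpha)\}$. We fix such a $\tau$, then $\beta'$, then $\delta$.

Given $t_0>0$, we have $\lambda^{2-\beta'}t_0\ge2T$ for all but finitely many $N$. For $t\ge t_0$, Lemma \ref{long} then gives
$$\|w_N(t)\|_{\dot H^m}\le C_m\lambda^{-\beta'}t_0^{-m/\alpha}+C_m\lambda^{m}e^{-c/\ell}\le C_{m,t_0}\lambda^{-\beta'}.$$
The remaining values of $N$ are absorbed in the constant. The first part follows by taking $q$ small.

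In the inviscid case, use the same scaling with $\lambda^{2-\beta'}=t_*$. The lower bound holds for $12/t_*\le t\le1$ with an extra factor $t^s$, and the limit exponent is \eqref{exponent} with $\alpha=0$.
\end{proof}

Write $\mathcal T_Ru(x)=u(x_1+R,x_2)$. Solutions placed far apart barely interact.

\begin{lemma}\label{glue}
Let $u_1,u_2$ be smooth solutions of \eqref{SQGnu} on $[0,T_0]$. For large $R$, the smooth solution $u_R$ with datum $u_1(0)+\mathcal T_Ru_2(0)$ exists on $[0,T_0]$. As $R\to\infty$, for all $m$ and $s$ and uniformly in time,
$$\|u_R-u_1-\mathcal T_Ru_2\|_{H^m}\to0,\qquad\|u_R\|_{H^s}^2\to\|u_1\|_{H^s}^2+\|u_2\|_{H^s}^2 .$$
\end{lemma}

\begin{proof}
The trajectories of $u_1$ and $u_2$ are compact in each $H^m$. So the cross terms $v(u_1)\cdot\nabla\mathcal T_Ru_2$ and $v(\mathcal T_Ru_2)\cdot\nabla u_1$ tend to zero in $L^2$, and $\langle u_1,\mathcal T_Ru_2\rangle_{H^s}\to0$, uniformly in time. By Lemma \ref{weakstrong}, $u_R-u_1-\mathcal T_Ru_2\to0$ in $L^2$ while $u_R$ exists. As long as $L(u_R)\le L(u_1)+L(u_2)+1$, estimate \eqref{energy} bounds all Sobolev norms of $u_R$ uniformly in $R$. By interpolation the convergence then holds in every $H^m$. This improves the bound on $L(u_R)$, and we conclude by continuity.
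\end{proof}

To have growth at all small times we must use every dyadic $N$. The tails of the resulting datum are too large for Lemma \ref{weakstrong} to give uniqueness, so we need a local form of stability.

\begin{lemma}\label{local}
Let $\phi$ be a smooth solution of \eqref{SQG} on $[0,T_0]$, and let $u_n$ be admissible solutions on the same interval. If $u_n(0)$ is bounded in $L^2$ and tends to $\phi(0)$ in $L^2_{loc}$, then $u_n\to\phi$ in $L^2_{loc}([0,T_0]\times\R^2)$.
\end{lemma}

\begin{proof}
The difference $D_n=u_n-\phi$ solves
$$\p_tD_n+v(u_n)\cdot\nabla D_n+\Lambda^\alpha D_n=-v(D_n)\cdot\nabla\phi .$$
Both $D_n$ and $v(D_n)$ are bounded in $L^\infty_tL^2\cap L^2_tH^{\alpha/2}$, and their time derivatives are bounded in $L^\infty_tH^{-3}$. By the Aubin--Lions lemma, along a subsequence they converge in $L^2_{loc}$ to $D$ and $v(D)$, for some $D\in L^\infty_tL^2$. It suffices to show that $D=0$.

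We renormalize the equation as in \cite{DL}; see \cite{Y} for the $H^{1/2}$ form of the argument. For $A>0$ let $\Gamma(z)=2A(\sqrt{A^2+z^2}-A)$. This function is convex and increases to $z^2$ as $A\to\infty$. It satisfies
$$0\le\Gamma(z)\le\min\{z^2,2A|z|\},\qquad|\Gamma'(z)|\le2\min\{|z|,A\}.$$
Mollify the equation at scale $h$. With $\delta_zu=u-u(\cdot-z)$, incompressibility bounds the $L^1$ norm of the transport commutator by
$$C\int_{|z|\le h}|z|^{-3}\|\delta_zv(u_n)\|\,\|\delta_zD_n\|\,dz .$$
By admissibility, this tends to zero in $L^1(t_1,T_0)$ as $h\to0$, for any $t_1>0$.

Let $\varphi_R=\varphi(\cdot/R)$, where $\varphi\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ near the origin. Multiply the mollified equation by $\varphi_R\Gamma'$, and use the pointwise inequality $\Gamma'(u)\Lambda^\alpha u\ge\Lambda^\alpha\Gamma(u)$ for convex $\Gamma$ (see \cite{CC}). Let $h\to0$ and then $t_1\to0$. The last limit is allowed because Leray solutions are strongly continuous in $L^2$ at $t=0$. We obtain
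$$\int\varphi_R\Gamma(D_n(t))\le\int\varphi_RD_n(0)^2+C\Big(\frac AR+\frac1{R^{\alpha}}\Big)+2\int_0^t\!\!\int|D_n||v(D_n)||\nabla\phi| .$$
Since $\nabla\phi$ vanishes at infinity, the last term converges as $n\to\infty$. Letting $n$, $R$ and $A$ tend to infinity, in this order, we get
$$\|D(t)\|^2\le2\int_0^t\|\nabla\phi\|_{L^\infty}\|D\|^2\qquad\text{for almost every }t .$$
Hence $D=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $\epsilon\le1$. Let $u_j=w_{2^j}$ for $j\ge j_0$, where $j_0\ge3$ is large. The datum is
$$w_0=\sum_{j\ge j_0}\mathcal T_{R_j}u_j(0),$$
so that $\|w_0\|_{H^\beta}\le\sum_{j\ge j_0}2^{-jq}\le\epsilon$. Let $\tilde w_J$ be the smooth solution whose datum is the sum over $j_0\le j\le J$, with $\tilde w_{j_0-1}=0$. Below, $B_R$ is the ball of radius $R$ centered at the origin.

\emph{Step 1: choice of the translations.} Once $\tilde w_j$ is defined on $[0,1]$, Lemma \ref{local} gives $\eta_j>0$ with the following property. If $T_0\in\{1,\frac12,\dots,\frac1j\}$ and $u$ is admissible on $[0,T_0]$ with $\|u(0)\|\le1$, then
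\begin{equation}\label{eta}
\|u(0)-\tilde w_j(0)\|_{L^2(B_{1/\eta_j})}\le\eta_j\quad\Longrightarrow\quad\|u-\tilde w_j\|_{L^2([0,T_0]\times B_j)}\le2^{-j}.
\end{equation}
By Lemma \ref{glue}, we can choose $R_J$ inductively so large that $\tilde w_J$ exists on $[0,1]$ and, on that interval,
\begin{align}
&\|\tilde w_J-\tilde w_{J-1}-\mathcal T_{R_J}u_J\|_{H^J}\le2^{-J},\label{g1}\\
&\|\tilde w_J\|_{H^s}\ge\max\{\|\tilde w_{J-1}\|_{H^s},\|u_J\|_{H^s}\}-2^{-J},\label{g2}\\
&\|\mathcal T_{R_J}u_J(0)\|_{L^2(B_{1/\eta_j})}\le2^{-J}\eta_j\qquad\text{for }j_0\le j<J.\label{g3}
\end{align}

\emph{Step 2: the limit.} By \eqref{g1} and Theorem \ref{blocks}, the sequence $\tilde w_J$ converges in $C([0,1];L^2)$, and in $C([t_0,1];H^m)$ for all $m$ and $t_0>0$. Its limit $w$ solves \eqref{SQG} with datum $w_0$, is smooth for $t>0$, and satisfies the energy equality. Moreover $\|w(1)\|_{H^3}\le\sum_{j\ge j_0}(C2^{-jq}+2^{-j})$. For large $j_0$ this is small, so $w$ extends to a solution that is smooth for all $t>0$.

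\emph{Step 3: uniqueness.} Let $u$ be admissible on $[0,T]$ with datum $w_0$, and pick an integer $i$ with $T_0=1/i\le T$. By \eqref{g3}, the hypothesis of \eqref{eta} holds for every $j$. Letting $j\to\infty$ gives $u=w$ on $[0,T_0]$. Since $w$ satisfies the energy equality, $u$ is also a Leray solution starting from time $T_0$. Lemma \ref{weakstrong} gives $u=w$ on $[T_0,T]$.

\emph{Step 4: loss of regularity.} By \eqref{g2}, $\|w(t)\|_{H^s}\ge\|u_j(t)\|_{H^s}-1$ for all $j\ge j_0$ and $t\in(0,1]$. Every small $t>0$ lies in an interval $[2^{-(j+1)p},2^{-jp}]$ with $j\ge j_0$, and there
$$\|w(t)\|_{H^s}\ge2^{jq}-1\ge2^{-q}t^{-q/p}-1 .$$
The theorem follows with $a=q/(2p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Choose countably many $\varphi_i\in C_c^\infty$, each equal to $1$ near some point $x_i$, so that every ball contains the support of one of them. For any nonzero $\varphi\in C_c^\infty$ there is then an $i$ with $\|\varphi_iu\|_{H^\beta}\le C\|\varphi u\|_{H^\beta}$ for all $u$.

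Let $\mathcal N(u)$ be either $\|u\|_{H^s}$ or one of the seminorms $\|\varphi_iu\|_{H^\beta}$. Each of these is lower semicontinuous on $L^2$. For $n\in\mathbb N$, consider the data all of whose Leray solutions on $[0,1/n]$ satisfy $\sup_t\mathcal N(w(t))>n$, and let $\mathcal O$ be the interior of this set in $H^\beta$. It suffices to show that each such $\mathcal O$ is dense. So let $u$ be a smooth solution on some interval $[0,T_0]$, $T_0\le1/n$, with an arbitrary datum in $H^\infty$.

Suppose first that $\mathcal N$ is the $H^s$ norm. Theorem \ref{blocks} and Lemma \ref{glue} give smooth solutions that start arbitrarily close to $u(0)$ in $H^\beta$ and reach $\mathcal N>n$ before time $T_0$. By Lemma \ref{weakstrong} and lower semicontinuity, their data lie in $\mathcal O$.

Now let $\mathcal N=\|\varphi_i\,\cdot\|_{H^\beta}$ and $\epsilon>0$. The second part of Theorem \ref{blocks}, with $s=\beta$, gives a smooth inviscid solution $\vartheta$ on $[0,1]$ with
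$$\|\vartheta(0)\|_{H^\beta}\le\epsilon,\qquad\|\vartheta(1)\|_{\dot H^\beta}>n+\sup_t\mathcal N(u(t)).$$
Its datum is a Schwartz function, transported by a bounded Lipschitz field, so $|x|\nabla\vartheta$ is bounded in $L^2$. Let $X(t)$ be the trajectory of $v(u)$ that starts at $x_i$. For large $\lambda$ and $t\le t_\lambda=\lambda^{\beta-2}$, set
$$\phi=u+\vartheta_\lambda,\qquad\vartheta_\lambda(x,t)=\lambda^{1-\beta}\vartheta\big(\lambda(x-X(t)),\lambda^{2-\beta}t\big).$$
Then $\|\phi(0)-u(0)\|_{H^\beta}\le\epsilon$ and $\int_0^{t_\lambda}\|\nabla\phi\|_{L^\infty}\le C$. The function $\phi$ solves \eqref{SQG} up to the error
$$E=(v(u)-\dot X)\cdot\nabla\vartheta_\lambda+v(\vartheta_\lambda)\cdot\nabla u+\Lambda^\alpha\vartheta_\lambda,\qquad\|E\|\le C\lambda^{\alpha-\beta}.$$
By Lemma \ref{weakstrong}, every Leray solution with $\|w(0)-\phi(0)\|\le\lambda^{\alpha-2}$ satisfies
$$\|w(t_\lambda)-\phi(t_\lambda)\|\le C\lambda^{\alpha-2}=o(\lambda^{-\beta}).$$
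Also $\|(1-\varphi_i)\vartheta_\lambda(t_\lambda)\|=o(\lambda^{-\beta})$. So, after undoing the scaling, $\varphi_i(w-u)(t_\lambda)$ converges to $\vartheta(1)$ in $L^2$, uniformly over all such $w$. The scaling preserves the $\dot H^\beta$ norm. By lower semicontinuity, $\mathcal N(w(t_\lambda))>n$ for large $\lambda$, and hence $\phi(0)\in\mathcal O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inviscid}]
We construct smooth inviscid solutions $\tilde w_J$ on $[0,1]$ and numbers $\eta_J>0$ by induction, starting from $\tilde w_0=0$. By Theorem \ref{blocks} and Lemma \ref{glue}, there is $\tilde w_J$ with
$$\|\tilde w_J(0)-\tilde w_{J-1}(0)\|_{H^\beta}\le2^{-J}\min\{\epsilon,\eta_1,\dots,\eta_{J-1}\},\qquad\|\tilde w_J(t)\|_{H^s}\ge J+2\ \text{ on }[1/J,1].$$
Up to an error of at most $1$, the $H^s$ norm of $\tilde w_J(t)$ is carried by a bounded set of frequencies independent of $t$. So Lemma \ref{weakstrong} gives $\eta_J>0$ such that every Leray solution $u$ with $\|u(0)-\tilde w_J(0)\|\le\eta_J$ satisfies
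$$\|u(t)-\tilde w_J(t)\|\le2^{-J}\ \text{ on }[0,1],\qquad\|u(t)\|_{H^s}\ge J\ \text{ on }[1/J,1].$$
This applies to $\tilde w_{J'}$ for all $J'>J$. Hence $\tilde w_J$ converges in $C([0,1];L^2)$ to a Leray solution $w$, whose datum satisfies $\|w_0\|_{H^\beta}\le\epsilon$. It also applies, for every $J$, to any Leray solution with datum $w_0$. This gives both uniqueness and $w(t)\notin H^s$ for $t\in(0,1]$.
\end{proof}

\begin{remark}\label{sparse}
In the proof of Theorem \ref{main} one can replace the frequencies $2^j$ by a sequence that grows fast enough for this last argument to apply. The solution is then unique among all Leray solutions also when $\alpha<1$, and the bound $\|w(t)\|_{H^s}\ge t^{-a}$ holds along a sequence of times tending to zero.
\end{remark}

\end{document}
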